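\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\theoremstyle{plain}
\newcommand{\mainname}{}
\newtheorem*{mainthm}{\mainname}
\newenvironment{main}[1]{\renewcommand{\mainname}{#1}\begin{mainthm}}{\end{mainthm}}

\newcommand{\Hyp}{\mathbb H}
\newcommand{\AdS}{\mathbb A\mathrm d\mathbb S}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\crn}[1]{\|#1\|_{cr}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Convex hulls, harmonic and minimal extensions]{Convex hulls, optimal bounds in the Schoen conjecture and minimal extensions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal dilatation $K$ of the harmonic extension of a quasisymmetric homeomorphism $\phi$ of the circle satisfies $C^{-1}\|\phi\|\le\ln K\le C\|\phi\|$, where $\|\phi\|$ is the cross-ratio norm and $C$ is universal. The upper bound comes from a new existence theorem: a map between pinched Hadamard manifolds which preserves alignment up to an error $A$ is within distance $C(1+A)$ of a harmonic map. This contains the existence part of the Schoen--Li--Wang conjecture, and applies to the projection onto any convex set.

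The same geometry solves the asymptotic Plateau problem in a product of two pinched Hadamard manifolds, in every dimension and codimension, for boundary data which project injectively to both factors.
\end{abstract}

\maketitle

\section*{Introduction}

An orientation-preserving homeomorphism $\phi$ of $\RP^1=\partial\Hyp^2$ extends to a quasiconformal map of the hyperbolic plane exactly when it is \emph{quasisymmetric}. This means that its \emph{cross-ratio norm}
\[
\crn\phi=\sup_{cr(a,b,c,d)=-1}\bigl|\ln|cr(\phi(a),\phi(b),\phi(c),\phi(d))|\bigr|
\]
is finite. Several constructions single out one extension, and for each of them a basic problem is to read the maximal dilatation $K$ from $\phi$. An inequality $\ln K\le C\crn\phi$ holds for the extensions of Beurling--Ahlfors \cite{BA} and Douady--Earle \cite{DE,HM}. Seppi \cite{Sep} proved it for the minimal Lagrangian extension of Bonsante and Schlenker \cite{BS}, whose graph is a minimal surface in $\Hyp^2\times\Hyp^2$. His proof rests on a convex hull in Anti-de Sitter space, which traps the maximal surface associated with the extension.

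The harmonic extension is missing from this list. Its existence was conjectured by Schoen \cite{Sch} and proved by Markovi\'c \cite{Mar17}; uniqueness is due to Li and Tam \cite{LT}. The higher-dimensional conjecture of Li and Wang \cite{LW} was settled in \cite{Mar15,LM,BH17}. Benoist and Hulin \cite{BH21} then treated all \emph{pinched Hadamard manifolds}, that is, complete simply connected manifolds of dimension at least two with curvature in an interval $[-b^2,-1]$. See also \cite{SW} for singular targets, and \cite{DMM,MY} for recent work in the plane. The existence proofs bound the distance from the harmonic map to a given quasiconformal or quasi-isometric map. To our knowledge they do not determine how the dilatation grows with $\crn\phi$.

The harmonic extension therefore exists in great generality but lacks sharp estimates. The minimal extension has good estimates, but its construction is tied to $\AdS^3$. In this paper we remove both limitations with one device, a pair of convex sets which plays the role of the Anti-de Sitter convex hull.

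\subsection*{Harmonic extensions of the circle}

Let $h_\phi$ be the quasiconformal harmonic extension of $\phi$, and let $\|q\|_\infty$ be the supremum of the hyperbolic norm of its Hopf differential. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$ for a universal constant $C$.

\begin{main}{Theorem 1.A}
There is a universal constant $C$ such that, for every quasisymmetric homeomorphism $\phi$ of $\RP^1$,
\[
C^{-1}\crn\phi\le\ln K(h_\phi)\le C\crn\phi .
\]
Moreover $\Lip(h_\phi)\asymp1+\crn\phi$ and $\|q\|_\infty\asymp\crn\phi+\crn\phi^2$.
\end{main}

The estimate has the right order for each individual $\phi$; we do not determine the best constants. For the minimal Lagrangian extension, the lower bound in \cite{Sep} is restricted to small norms (see also \cite{Sep2}). Theorem 1.A gives the optimal form of Markovi\'c's theorem: replacing a quasiconformal map by a harmonic one costs an exponential in the worst case, and never more.

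\begin{main}{Corollary 1.B}
The supremum of $\ln K(h_\phi)$, over all $\phi$ which admit a $K_0$-quasiconformal extension, is $\asymp K_0-1$.
\end{main}

By lifting to universal covers, the upper bound applies to harmonic diffeomorphisms of closed hyperbolic surfaces, with a constant independent of the genus and of the injectivity radius. Theorem 1.A is much stronger than this corollary, because the best $K_0$ can itself be exponential in $\crn\phi$.

\subsection*{Harmonic maps in every dimension}

Let $X$ and $Y$ be pinched Hadamard manifolds, and let $[z,z']$ denote the geodesic from $z$ to $z'$. The \emph{alignment constant} of a map $f:X\to Y$ is
\[
A(f)=\sup\bigl\{d\bigl(f(x),[f(z),f(z')]\bigr)\ :\ d(x,[z,z'])\le1\bigr\}.
\]
It is finite precisely when $f$ is coarsely Lipschitz and alignment preserving in the sense of \cite{DT}.

\begin{main}{Theorem 2.A}
For every map $f:X\to Y$ with $A(f)<\infty$ there is a harmonic map $h:X\to Y$ such that
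\[
\sup_X d(h,f)+\Lip(h)\le C\,(1+A(f)).
\]
The constant $C$ depends only on the dimensions and the curvature bounds.
\end{main}

The proof is short and uses none of the earlier solutions of the conjecture. It has three consequences.

\begin{main}{Corollary 2.B}
An $(L,a)$-quasi-isometric embedding of $X$ in $Y$ is within distance $CL^2(1+a)$ of a harmonic map.
\end{main}

The bound obtained in this generality in \cite[Section 4]{BH21} is exponential in a power of $L$.

\begin{main}{Corollary 2.C}
For $n\ge2$, the quasi-isometric harmonic extension to $\Hyp^{n+1}$ of a $K$-quasiconformal homeomorphism of $S^n$ is $C_nK^{1/(n-1)}$-Lipschitz. The exponent is optimal.
\end{main}

\begin{main}{Corollary 2.D}
The nearest-point projection of $X$ onto any nonempty closed convex subset is within distance $C$ of a harmonic map, where $C$ does not depend on the subset.
\end{main}

Harmonic maps close to projections were constructed by To\v si\'c \cite{Tos}, under assumptions on the ideal boundary of the convex set. A map with finite alignment constant may be constant on arbitrarily large regions. Thus Theorem 2.A involves no expansion hypothesis such as the stability condition of Riestenberg and Smillie \cite{RS}.

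\subsection*{Minimal extensions in every dimension}

Anderson \cite{And82} solved the asymptotic Plateau problem in hyperbolic space, and Bangert and Lang \cite{BL,Lan} extended his work to variable curvature. Much less is known in higher rank, see \cite{KM}. Kleiner and Lang \cite{KL} treat cycles of Euclidean volume growth whose dimension equals the rank. Certain minimal surfaces bounded by curves in flag manifolds are obtained from maximal surfaces \cite{BS,LTW}.

We work in $X\times Y$, compactified as $\overline X\times\overline Y$, where $\overline X=X\cup\partial X$. A \emph{complete minimizing $k$-submanifold} is the support of a locally rectifiable $k$-cycle modulo $2$, each compact piece of which has least mass for its boundary. It is smooth outside a closed set of dimension at most $k-2$ \cite{Fed70}.

\begin{main}{Theorem 3.A}
Let $\Sigma$ be a closed smooth manifold of dimension $k-1\ge1$. Let $\sigma=(\sigma_1,\sigma_2):\Sigma\to\partial X\times\partial Y$ be continuous, with $\sigma_1$ and $\sigma_2$ injective. Then there is a complete minimizing $k$-submanifold $M\subset X\times Y$ whose closure in $\overline X\times\overline Y$ is $M\cup\sigma(\Sigma)$.
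\end{main}

In particular the graph of every homeomorphism of $S^n$ bounds a minimal submanifold of $\Hyp^{n+1}\times\Hyp^{n+1}$. For quasiconformal data we have the same linear estimate as in Theorem 2.A.

\begin{main}{Theorem 3.B}
Suppose that $\sigma(\Sigma)$ is the graph of the boundary map of a quasi-isometric embedding $f:X\to Y$. Then $M$ can be chosen to project onto $X$ and to satisfy
\[
d(y,f(x))\le C\,(1+A(f))\qquad\text{for all }(x,y)\in M .
\]
\end{main}

Unlike the minimal Lagrangian extension, $M$ is not claimed to be a graph, nor to be unique.

\subsection*{Outline of the main proofs}

All the existence results rest on the following separation property.

\begin{main}{Proposition 4.A}
Let $f:X\to Y$ satisfy $N=1+A(f)<\infty$. Let $x\in X$, $y\in Y$ and $D=d(f(x),y)$. There are nonempty closed convex sets $H_1\subset X$ and $H_2\subset Y$ such that
\[
f(X\setminus H_1)\subset H_2,\qquad d(x,H_1)\ge\frac D{2N}-C,\qquad d(y,H_2)\ge\frac D2-C .
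\]
\end{main}

For Theorem 2.A we solve the Dirichlet problem on a large ball and, as in \cite{Mar17,BH17}, look at a point $x$ where $d(h,f)$ attains its maximum $D$. The new step is to take $y=h(x)$ and consider the subharmonic function $d(h,H_2)$. Outside $H_1$ it is at most $D$ and has zero boundary values. Since $H_1$ has small harmonic measure from $x$, this function cannot be close to $D/2$ at $x$ unless $D\le CN$.

For Theorems 3.A and 3.B we note that the graph of $f$ lies in $(H_1\times Y)\cup(X\times H_2)$. This set is not convex. However, its corner can be rounded so that the only negative principal curvature is smaller in size than each positive one. Hence it traps minimal submanifolds of dimension at least two, up to a universal distance.

For Theorem 1.A, it remains to compare the Lipschitz constant of $h_\phi$ with its dilatation, and to bound it from below by $\crn\phi$. The first comparison uses Seppi's gradient estimate for the principal curvatures of a maximal surface.

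\subsection*{Organization of the paper}

Section \ref{s:prelim} collects the facts we need about convex sets and harmonic maps. In Section \ref{s:hulls} we prove Proposition 4.A and relate the alignment constant to the cross-ratio norm. Section \ref{s:harmonic} proves Theorem 2.A and its corollaries, and Section \ref{s:minimal} proves Theorems 3.A and 3.B. In Section \ref{s:appl} we return to the plane and prove Theorem 1.A and Corollary 1.B.

\section{Pinched Hadamard manifolds and harmonic maps}\label{s:prelim}

Unless stated otherwise, $C$ denotes a positive constant which depends only on the dimensions and the curvature bounds, and which may change from line to line. A \emph{line} is a complete geodesic.

\subsection{Thin triangles and convex hulls}

In a triangle with vertices in $\overline X$, each side lies within distance $1$ of the union of the other two. Therefore
\begin{equation}\label{e:thin}
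d(p,[a,c])\ge\min\{d(p,[a,b]),\,d(p,[b,c])\}-1 .
\end{equation}
The triangle inequality gives $2d(p,[y,z])\ge d(p,y)+d(p,z)-d(y,z)$. Exchanging $p$ and $y$ and adding, we get
\begin{equation}\label{e:sum}
d(p,[y,z])+d(y,[p,z])\ge d(p,y)\qquad(p,y,z\in X).
\end{equation}
By comparison with $\Hyp^2$, if two ideal points are seen from $x$ at an angle $\theta$, the line $\ell$ joining them satisfies $\cosh d(x,\ell)\le1/\sin(\theta/2)$. Thus $d(x,\ell)<1$ for $\theta=\pi/2$, and $d(x,\ell)<2/3$ for $\theta=2\pi/3$.

A \emph{center} of an ideal triangle is a point within distance $1$ of its three sides; centers exist by thinness. The next two statements are immediate in a tree. They carry over to $X$ by Gromov's approximation of finite configurations by trees \cite[Chapter 2]{GH}.
\begin{itemize}
\item[(T1)] A point or a line which comes within distance $s$ of each side of an ideal triangle comes within distance $s+C$ of any center.
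\item[(T2)] Let $a,c,b,c'$ be distinct ideal points, $p\in[a,c]$ and $p'\in[b,c']$. A point within distance $s$ of each of the four lines from $\{a,c\}$ to $\{b,c'\}$ is within distance $s+C$ of $[p,p']$.
\end{itemize}

We also use a theorem of Anderson \cite{And83}, in the form given by Bowditch \cite[Section 2.5]{Bow}.
\begin{itemize}
\item[(H)] The closed convex hull of a set $E\subset X$ lies within distance $C$ of the union of the segments with endpoints in $E$.
\end{itemize}
Consequently $E$ and its convex hull have the same accumulation points in $\partial X$. Moreover, the convex hulls of shrinking neighborhoods of an ideal point shrink to that point.

\subsection{Distance from a convex set}

The following form of Hessian comparison allows us to work with convex sets that are not smooth.

\begin{lemma}\label{l:support}
Let $H\subset X$ be nonempty, closed and convex, and suppose $r=d(x,H)>0$. Near $x$ there is a smooth function $u\le d(\cdot,H)$ with $u(x)=r$ and $|\nabla u|\equiv1$, such that at $x$
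\[
\Hess u\ge\tanh(r)\,(g_X-du^2).
\]
\end{lemma}

\begin{proof}
Let $p$ be the point of $H$ nearest to $x$, and let $\nu$ be the unit vector at $p$ pointing to $x$. By convexity $H\subset\exp_p\{\langle\cdot,\nu\rangle\le0\}$. The hypersurface $\Pi=\exp_p(\nu^\perp)$ has zero second fundamental form at $p$, so it has no focal points along $[p,x]$. Its normal exponential map therefore defines a smooth signed distance function $u$ on a neighborhood of $[p,x]$, and $u\le0$ on $H$ near $p$.

For $x'$ close to $x$, the shortest segment from $x'$ to $H$ stays in this neighborhood. Hence $u(x')\le d(x',H)$. The Hessian bound is the Riccati comparison for curvature at most $-1$ and zero initial data.
\end{proof}

Let $\rho=d(\cdot,H)$. By the lemma, $\Delta\rho\ge\tanh\rho$ outside $H$ in the barrier sense. The function $F(t)=\arctan e^{-t}$ is decreasing and solves $F''+\tanh(t)F'=0$. It follows that
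\begin{equation}\label{e:omega}
\omega_H=\tfrac4\pi\arctan e^{-\rho}
\end{equation}
is superharmonic outside $H$. It equals $1$ on $H$ and satisfies $0<\omega_H\le\frac4\pi e^{-\rho}$.

\subsection{Harmonic maps}

We need three standard facts about maps into $Y$.
\begin{itemize}
\item On a closed ball of $X$, the Dirichlet problem for harmonic maps with smooth boundary values has a smooth solution \cite{Ham}.
\item If $h$ is harmonic and $H\subset Y$ is closed and convex, then $d(h,H)$ is subharmonic.
\item If $h$ is harmonic and maps $B(x,1)$ into a ball of radius $R$, then $\|dh(x)\|\le CR$. This is Cheng's lemma \cite{Che}, see \cite[Section 3.2]{BH21}.
\end{itemize}
We also recall that two harmonic maps at bounded distance from the same quasi-isometric embedding coincide \cite{LW,BH21}.

\section{Cross-ratio norm and convex hulls}\label{s:hulls}

\subsection{Separation by convex sets}

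Taking $z=z'$ in the definition of $A(f)$, we see that points at distance at most $1$ have images at distance at most $A(f)$. Moving from $x$ towards $[z,z']$ in unit steps gives
\begin{equation}\label{e:align}
d\bigl(f(x),[f(z),f(z')]\bigr)\le A(f)\bigl(1+d(x,[z,z'])\bigr).
\end{equation}

\begin{proof}[Proof of Proposition 4.A]
Put $p=f(x)$ and
\[
E_2=\{w\in Y:d(p,[w,y])\le D/2\},\qquad E_1=f^{-1}(Y\setminus E_2).
\]
Let $H_1$ and $H_2$ be the closed convex hulls of $E_1$ and $E_2$. Note that $p\in E_2$. If $E_1$ is empty, we take for $H_1$ a point very far from $x$. In all cases $f(X\setminus H_1)\subset H_2$.

For $w\in E_2$, inequality \eqref{e:sum} gives $d(y,[p,w])\ge D/2$. By \eqref{e:thin}, $d(y,[w,w'])\ge D/2-1$ for all $w,w'\in E_2$. Thus $d(y,H_2)\ge D/2-C$ by (H).

For $z,z'\in E_1$, the segments $[f(z),y]$ and $[y,f(z')]$ are at distance more than $D/2$ from $p$. By \eqref{e:thin} and \eqref{e:align},
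\[
D/2-1\le d\bigl(p,[f(z),f(z')]\bigr)\le N\bigl(1+d(x,[z,z'])\bigr).
\]
Using (H) again, we conclude that $d(x,H_1)\ge D/(2N)-C$.
\end{proof}

\begin{remark}\label{r:smooth}
In Theorems 2.A and 3.B we may assume that $f$ is smooth. Indeed, let $(\chi_i)$ be a smooth locally finite partition of unity with $\chi_i$ supported in $B(x_i,1)$. Let $\tilde f(x)$ be the center of mass of the points $f(x_i)$ with weights $\chi_i(x)$. Then $\tilde f$ is smooth and $d(\tilde f,f)\le A(f)$. By convexity of the distance, $A(\tilde f)\le3A(f)$.
\end{remark}

\subsection{From the boundary to the interior}

Let $\phi:\partial X\to\partial Y$ be injective. For a line $\ell=[a,b]$ write $\phi\ell=[\phi(a),\phi(b)]$, and set
\[
N(\phi)=1+\sup\{d(\phi\ell,\phi\ell'):d(\ell,\ell')\le2\}.
\]

\begin{prop}\label{p:extend}
Let $\phi$ be the boundary map of a quasi-isometric embedding $f_0:X\to Y$. There is a map $f$ at bounded distance from $f_0$ with $A(f)\le CN(\phi)$.
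\end{prop}

\begin{proof}
Write $N=N(\phi)$; we may assume it is finite. For each $x$ choose an ideal triangle $T_x$ whose vertices are seen from $x$ at mutual angles $2\pi/3$. Its sides pass within distance $2/3$ of $x$. Let $f(x)$ be a center of the triangle $\phi T_x$. By the Morse lemma, $f_0(x)$ is at uniformly bounded distance from the sides of $\phi T_x$. By (T1), $d(f,f_0)$ is bounded.

If $d(x,\ell)\le1$, then $\ell$ is within distance $2$ of each side of $T_x$. Hence $\phi\ell$ is within distance $N$ of each side of $\phi T_x$, and (T1) gives
\begin{equation}\label{e:line}
d(f(x),\phi\ell)\le N+C\qquad\text{whenever }d(x,\ell)\le1 .
\end{equation}
If $d(x,x')\le1/3$, then \eqref{e:line} applies to $x'$ and to the three sides of $T_x$. By (T1), $d(f(x),f(x'))\le N+C$. Therefore
\begin{equation}\label{e:coarse}
d(f(x),f(x'))\le CN\bigl(1+d(x,x')\bigr)\qquad\text{for all }x,x'\in X .
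\end{equation}

In view of \eqref{e:coarse}, it remains to bound $d(f(x),[f(z),f(z')])$ when $x$ lies on $[z,z']$ at distance more than $2$ from both ends. Extend the segment to a line $[a,b]$, so that $a,z,x,z',b$ are in this order. Let $c$ and $c'$ be the endpoints of rays perpendicular to this line at $z$ and $z'$.

The lines $[a,c]$ and $[b,c']$ pass within distance $1$ of $z$ and $z'$ respectively. By \eqref{e:line}, there are points $p\in\phi[a,c]$ and $p'\in\phi[b,c']$ within distance $CN$ of $f(z)$ and $f(z')$.

Now take $e\in\{a,c\}$ and $e'\in\{b,c'\}$. In the quadrilateral $e,z,z',e'$, the point $x$ is within distance $2$ of one of the sides other than $[z,z']$. The rays $[z,e]$ and $[z',e']$ are at distance more than $2$ from $x$, so $d(x,[e,e'])\le2$. By \eqref{e:line} and \eqref{e:coarse}, $f(x)$ is within distance $CN$ of the four lines $\phi[e,e']$. By (T2) it is within distance $CN$ of $[p,p']$, and hence of $[f(z),f(z')]$.
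\end{proof}

\subsection{Quasisymmetric and quasiconformal boundary maps}

We now estimate $N(\phi)$ in the two classical cases.

Let $a,b,c,d\in\RP^1$ be in cyclic order, and let $t$ be the distance between the lines $[a,b]$ and $[c,d]$. Consider the box of lines joining the arc $bc$ to the arc $da$. Its measure for the Liouville form $dx\,dy/(x-y)^2$ is $\ln(1+\sinh^2(t/2))$. If $t'$ is the distance between $[b,c]$ and $[d,a]$, then
\begin{equation}\label{e:cr}
\bigl\{|cr(a,b,c,d)|,\ |cr(a,b,c,d)|^{-1}\bigr\}=\bigl\{\sinh^2(t/2),\ \sinh^2(t'/2)\bigr\}.
\end{equation}
In particular the quadruples of cross-ratio $-1$ correspond to the boxes of measure $\ln2$.

\begin{lemma}\label{l:N}
\begin{enumerate}
\item A quasisymmetric homeomorphism $\phi$ of $\RP^1$ satisfies $N(\phi)\le2\crn\phi+4$.
\item For $n\ge2$, a $K$-quasiconformal homeomorphism $\phi$ of $S^n$ satisfies $N(\phi)\le C_nK^{1/(n-1)}$.
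\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lines which meet, or share an endpoint, have images at distance zero. Any other two lines at distance at most $2$ determine a box of measure at most $2\ln\cosh1<2\ln2$. This box is covered by two boxes of measure $\ln2$. By \eqref{e:cr}, each of these has an image of measure at most $\ln2+\crn\phi$. So the distance $t$ between the image lines satisfies $2\ln\cosh(t/2)\le2\ln2+2\crn\phi$. This gives $t\le2\crn\phi+4\ln2$.

(2) Suppose $d(\ell,\ell')\le2$ and $t=d(\phi\ell,\phi\ell')>0$. Take the hyperplanes orthogonal to the common perpendicular of $\phi\ell$ and $\phi\ell'$ at its two ends. They contain these lines, and their ideal boundaries bound a round ring of conformal capacity $|S^{n-1}|\,t^{1-n}$.

The preimage of the ring has capacity at most $K|S^{n-1}|\,t^{1-n}$. Its complementary components contain the endpoints of $\ell$ and of $\ell'$ respectively. After an isometry, both lines pass within distance $1$ of the origin of the ball model. Both components then have spherical diameter bounded below, so the capacity is at least a constant $c_n>0$ \cite[Section 12]{Vai}. Hence $t^{n-1}\le C_nK$.
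\end{proof}

\section{Harmonic maps at bounded distance}\label{s:harmonic}

\subsection{The main estimate}

\begin{proof}[Proof of Theorem 2.A]
By Remark \ref{r:smooth} we assume that $f$ is smooth. Put $N=1+A(f)$. Let $B\subset X$ be a closed ball, and let $h:B\to Y$ be harmonic with $h=f$ on $\partial B$. Let $D$ be the maximum of $d(h,f)$, attained at a point $x$. We claim that $D\le CN$.

Apply Proposition 4.A to $x$ and $y=h(x)$. We may assume that $D/N$ is so large that $x\notin H_1$ and $d(y,H_2)\ge D/4$. Consider the subharmonic function
\[
s=d(h,H_2)\qquad\text{on }\ \Omega=\operatorname{int}(B)\setminus H_1 .
\]
Since $f(\overline\Omega)\subset H_2$, we have $s\le d(h,f)$ on $\overline\Omega$. Hence $s\le D$ on $\overline\Omega\cap H_1$, and $s=0$ on $\overline\Omega\cap\partial B$. So $s\le D\,\omega_{H_1}$ on $\partial\Omega$, where $\omega_{H_1}$ is the superharmonic function \eqref{e:omega}. The maximum principle gives
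\[
\frac D4\le s(x)\le D\,\omega_{H_1}(x)\le\frac{4D}\pi\,e^{-d(x,H_1)} .
\]
Thus $d(x,H_1)\le2$. Since $d(x,H_1)\ge D/(2N)-C$, the claim follows.

If $B(z,1)\subset B$, then $h$ maps $B(z,1)$ into the ball of radius $CN$ about $f(z)$. By Cheng's lemma, $\|dh(z)\|\le CN$. Now let $B$ exhaust $X$. By the Arzel\`a--Ascoli theorem and elliptic estimates, a subsequence converges to a harmonic map on $X$ which satisfies both bounds.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary 2.B]
By the quantitative Morse lemma \cite{GS}, an $(L,a)$-quasi-geodesic lies within distance $CL^2(1+a)$ of the segment joining its ends. Hence $A(f)\le CL^2(1+a)$, and Theorem 2.A applies.
\end{proof}

Proposition \ref{p:extend}, Theorem 2.A and uniqueness give a bound in terms of the boundary map alone. If $h:X\to Y$ is a harmonic quasi-isometric embedding with boundary map $\phi$, then
\begin{equation}\label{e:lip}
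\Lip(h)\le C\,N(\phi).
\end{equation}

\begin{proof}[Proof of Corollary 2.C]
The bound follows from \eqref{e:lip} and Lemma \ref{l:N}(2). For optimality, let $\alpha\ge1$. The map $x\mapsto|x|^{\alpha-1}x$ is $\alpha^{n-1}$-quasiconformal, and it conjugates $x\mapsto ex$ to $x\mapsto e^\alpha x$. By uniqueness, its harmonic extension intertwines two translations of lengths $1$ and $\alpha$. So its Lipschitz constant is at least $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary 2.D]
Let $P$ be the projection. A point within distance $1$ of $[z,z']$ is within distance $3$ of
\[
[z,P(z)]\cup[P(z),P(z')]\cup[P(z'),z'] .
\]
The map $P$ is $1$-Lipschitz and sends this set onto $[P(z),P(z')]$. Hence $A(P)\le3$.
\end{proof}

\section{Minimal submanifolds in a product}\label{s:minimal}

Write $Z=X\times Y$, $\overline Z=\overline X\times\overline Y$ and $n=\dim Z$. Throughout this section $2\le k<n$, and chains are rectifiable with coefficients in $\mathbb Z/2$. We use their compactness, slicing and deformation theorems, see \cite{Fle} and \cite[4.2.26]{Fed69}. A mass-minimizing chain is stationary away from its boundary.

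\subsection{Barriers}

We recall White's maximum principle \cite{Whi}. Let a smooth domain contain the support of a stationary $k$-varifold, and let $p$ be a point of its boundary. Suppose that the $k$ smallest principal curvatures at $p$, for the inward normal, have positive sum. Then $p$ is not in the support. The statement is local.

\begin{prop}\label{p:barrier}
Let $H_1\subset X$ and $H_2\subset Y$ be nonempty closed convex sets. Let $T$ be a compactly supported minimizing $k$-chain with
\[
\spt\partial T\subset(H_1\times Y)\cup(X\times H_2).
\]
Then $\min\{d(x,H_1),d(y,H_2)\}\le4$ for all $(x,y)\in\spt T$.
\end{prop}

\begin{proof}
Set $\Phi(x,y)=e^{-d(x,H_1)/3}+e^{-d(y,H_2)/3}$. Since $1+3\ln2<4$, it is enough to show that $\Phi\ge e^{-1/3}$ on $\spt T$. Suppose not, and let $p=(x,y)$ be a minimum point of $\Phi$ on $\spt T$. At $p$ both distances exceed $1$, so $p\notin\spt\partial T$.

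Let $u$ and $v$ be the functions given by Lemma \ref{l:support} for $(x,H_1)$ and $(y,H_2)$. The smooth function
\[
\Psi=-3\bigl(e^{-u/3}+e^{-v/3}\bigr)
\]
satisfies $\Psi\le-3\Phi$, with equality at $p$. So its restriction to $\spt T$ has a local maximum at $p$. Put $a=e^{-u(x)/3}$ and $b=e^{-v(y)/3}$. At $p$,
\[
d\Psi=a\,du+b\,dv,\qquad
\Hess\Psi=a\Hess u+b\Hess v-\tfrac13\bigl(a\,du^2+b\,dv^2\bigr).
\]
The kernel of $d\Psi$ is the sum of $\ker du\cap\ker dv$ and the line spanned by the unit vector
\[
\xi=\frac{b\nabla u-a\nabla v}{\sqrt{a^2+b^2}} .
\]
Since $u$ and $v$ have unit gradient, this splitting is orthogonal for both the metric and $\Hess\Psi$. On the first summand the eigenvalues of $\Hess\Psi$ are at least $\tanh(1)\min\{a,b\}$. On the second,
\[
\Hess\Psi(\xi,\xi)=-\frac{ab(a+b)}{3(a^2+b^2)}\ge-\frac23\min\{a,b\}.
\]
As $\tanh1>2/3$ and $k\ge2$, the $k$ smallest eigenvalues on $\ker d\Psi$ have positive sum. Up to the factor $|d\Psi|$, these eigenvalues are principal curvatures of the boundary of $\{\Psi\le\Psi(p)\}$. This contradicts the maximum principle.
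\end{proof}

\subsection{Local mass bounds}

The next lemma is the reason for working modulo $2$; compare \cite{Lan}.

\begin{lemma}\label{l:mass}
For each $p\in Z$ there is a constant which bounds the mass in $B(p,1)$ of every minimizing $k$-chain with no boundary in $B(p,2)$.
\end{lemma}

\begin{proof}
Let $m(r)$ be the mass of such a chain $T$ in $B(p,r)$. We work in the exponential chart at $p$, which is bi-Lipschitz on bounded sets. For almost every $r\in(1,2)$, the restriction $T_r$ of $T$ to $B(p,r)$ has boundary of mass at most $m'(r)$.

Apply the deformation theorem to $T_r$ with a grid of size $\epsilon\le1$. It gives a chain $P+R$ with the same boundary as $T_r$, where $R$ has mass at most $C\epsilon\,m'(r)$ and $P$ is a sum of $k$-faces of the grid in a fixed bounded set. Each face has coefficient $0$ or $1$, so $P$ has mass at most $C\epsilon^{k-n}$. By minimality,
\[
m(r)\le C\epsilon^{k-n}+C\epsilon\,m'(r).
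\]
If $m(1)\ge2C$, choose $\epsilon$ so that the first term equals $m(r)/2$. We get $m'\ge c\,m^{1+1/(n-k)}$ almost everywhere on $(1,2)$, for some $c>0$. The function $m$ is nondecreasing and finite, so integration gives $m(1)^{-1/(n-k)}\ge c/(n-k)$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem 3.A]
Put $\Gamma=\sigma(\Sigma)$. Injectivity of $\sigma_1$ implies $k\le\dim X<n$. Choose smooth maps $\sigma^j:\Sigma\to Z$ which converge uniformly to $\sigma$ in $\overline Z$. Let $T_j$ be a compactly supported minimizing chain with boundary $\sigma^j_\#[\Sigma]$. It exists because balls of $Z$ are convex, and the projections onto them do not increase mass.

The boundaries leave every compact set. By Lemma \ref{l:mass}, a subsequence converges to a locally rectifiable minimizing cycle $T$, possibly zero. By the lower density bound for minimizers, the supports converge locally to $M=\spt T$. Let $\mathcal L\subset\overline Z$ be the compact set of all subsequential limits of sequences $z_j\in\spt T_j$. Then $\mathcal L\cap Z=M$.

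\smallskip
\emph{Step 1: $\mathcal L\subset Z\cup\Gamma$.} Let $p=(p_1,p_2)\in\overline Z$ lie outside $Z\cup\Gamma$. By symmetry we may assume $p_2\in\partial Y$. Since $\sigma_2$ is injective and $p\notin\Gamma$, there is $s\in\Sigma$ with $\sigma_2^{-1}(p_2)\subset\{s\}$ and $\sigma_1(s)\ne p_1$.

By (H), there is an open neighborhood $U_1$ of $\sigma_1(s)$ such that the closed convex hull $H_1$ of $U_1\cap X$ satisfies $d(\cdot,H_1)>4$ near $p_1$. The compact set $\sigma_2(\Sigma\setminus\sigma_1^{-1}(U_1))$ does not contain $p_2$. So it has a nonempty open neighborhood $U_2$ whose closure does not contain $p_2$. Let $H_2$ be the closed convex hull of $U_2\cap Y$. By (H), $d(\cdot,H_2)>4$ near $p_2$.

The open set $(U_1\times\overline Y)\cup(\overline X\times U_2)$ contains $\Gamma$, and hence contains $\sigma^j(\Sigma)$ for large $j$. By Proposition \ref{p:barrier}, $\spt T_j$ then avoids a fixed neighborhood of $p$. Thus $p\notin\mathcal L$.

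\smallskip
\emph{Step 2: $\Gamma\subset\overline M$.} A closed manifold is a neighborhood retract in Euclidean space. Hence $\sigma^{-1}:\Gamma\to\Sigma$ extends to a continuous map $\rho:W\to\Sigma$ on an open neighborhood $W$ of $\Gamma$ in $\overline Z$. We can take $\rho$ smooth on $W\cap Z$. By Step 1, $\mathcal L\setminus W$ is a compact subset of $Z$, so it lies in an open ball $B_{R_0}$ about a base point. For large $j$ we have $\spt T_j\subset W\cup B_{R_0}$, and $\rho\circ\sigma^j$ is homotopic to the identity.

Fix $R>R_0$, and take $j$ so large that $\sigma^j(\Sigma)$ lies outside $B_{R+1}$. For almost every $r\in(R,R+1)$, the part of $T_j$ outside $B_r$ is a homology in $W$ between $\partial T_j$ and the slice of $T_j$ by $\partial B_r$. So $\rho$ maps this slice to the fundamental class of $\Sigma$ modulo $2$. In particular $\rho$ maps $\spt T_j\cap(\overline B_{R+1}\setminus B_R)$ onto $\Sigma$. Letting $j\to\infty$, the same holds for $M\cap(\overline B_{R+1}\setminus B_R)$.

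Given $s\in\Sigma$, we thus find points of $M\cap\rho^{-1}(s)$ leaving every compact set. By Step 1 they accumulate only on $\Gamma$. By continuity of $\rho$ they converge to $\sigma(s)$.
\end{proof}

\begin{proof}[Proof of Theorem 3.B]
Assume that $f$ is smooth, by Remark \ref{r:smooth}. Identify $\Sigma=\partial X$ with the unit sphere of $T_oX$. In the previous proof take
\[
\sigma^j(\theta)=\bigl(\exp_o(j\theta),\,f(\exp_o(j\theta))\bigr).
\]
Let $(x,y)\in\spt T_j$ and $D=d(f(x),y)$, and let $H_1,H_2$ be given by Proposition 4.A. The graph of $f$, and with it $\spt\partial T_j$, lies in $(H_1\times Y)\cup(X\times H_2)$. Proposition \ref{p:barrier} gives $D\le C(1+A(f))$. This bound passes to $M$.

The projection of $T_j$ to $X$ is a compactly supported chain of top dimension bounded by the sphere of radius $j$. It is therefore the ball of radius $j$. So for each $x\in X$ and all large $j$, the set $\spt T_j$ contains a point $(x,y_j)$. The points $y_j$ stay bounded by the estimate just proved. Hence $M$ projects onto $X$.
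\end{proof}

\section{Application: the dilatation of harmonic extensions}\label{s:appl}

We use the disc model of $\Hyp^2$, with metric $g_0$. All constants in this section are universal.

\subsection{Harmonic diffeomorphisms and maximal surfaces}

Let $h=h_\phi$ and $K=K(h)$. The map $h$ is a diffeomorphism and a quasi-isometry. Let $q$ be its Hopf differential, $|q|$ its norm for $g_0$, and $Q=\|q\|_\infty$. Write
\[
h^*g_0=q+\bigl(e^{2u}+|q|^2e^{-2u}\bigr)g_0+\bar q ,
\]
where $e^{2u}$ is the holomorphic energy density. The Beltrami coefficient of $h$ is $\mu_h=e^{-2u}\bar q/g_0$. With $\lambda=|\mu_h|=|q|e^{-2u}$ we have
\[
K=\sup\frac{1+\lambda}{1-\lambda},\qquad\|dh\|=e^u(1+\lambda).
\]
The Bochner formula reads
\begin{equation}\label{e:bochner}
\Delta u=e^{2u}-|q|^2e^{-2u}-1 .
\end{equation}
By Wan's theorem \cite{Wan}, $Q$ is finite and $u$ is the unique solution of \eqref{e:bochner} for which $g=e^{2u}g_0$ is complete. It lies between the constant sub- and supersolutions:
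\begin{equation}\label{e:wan}
1\le e^{2u}\le1+Q .
\end{equation}
Since $\lambda<1$, it follows that
\begin{equation}\label{e:LQ}
\max\{1,\sqrt Q\}\le\Lip(h)\le2\sqrt{1+Q}.
\end{equation}

Equation \eqref{e:bochner} says that $g$ has curvature $-1+\lambda^2$. Thus $g$ and $\operatorname{Re}q$ are the fundamental forms of a complete, hence entire, maximal surface in $\AdS^3$. Its principal curvatures are $\pm\lambda$, and $\sup\lambda<1$. For such surfaces, \cite[Proposition 4.1]{Sep} provides a universal constant $M_0$ such that
\begin{equation}\label{e:seppi}
v=-\ln(1-\lambda)\ \text{ is $M_0$-Lipschitz for the metric }g .
\end{equation}
Seppi attributes the estimates behind this result to unpublished work of Bonsante, Schlenker and Wolf.

\subsection{Large distortion}

The next proposition is a quantitative form of Wan's criterion for quasiconformality. The use of flat discs and of exponential decay goes back to \cite{Min,AMM}.

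\begin{prop}\label{p:KQ}
We have $1+\ln K\asymp1+\sqrt Q$.
\end{prop}

\begin{proof}
Let $p$ be a point with $v(p)>\ln2$, and put $R=(v(p)-\ln2)/M_0$. By \eqref{e:seppi}, $\lambda\ge1/2$ on the $g$-ball of radius $R$ about $p$. On this ball $q$ has no zeros, and its flat metric $|q|g_0=\lambda g$ is at least $g/2$. So the flat geodesics from $p$ exist up to length $R/2$.

The exponential map of the flat metric is therefore a holomorphic map from the Euclidean disc of radius $R/2$ to $\Hyp^2$, and it pulls the flat metric back to the Euclidean one. The Schwarz lemma gives $|q|(p)\ge R^2/16$. Hence $v\le\ln2+4M_0\sqrt Q$ everywhere. Since $K\le2\sup e^v$, we get $\ln K\le C(1+\sqrt Q)$.

For the converse we may assume $Q\ge1$. After an isometry of the domain, $|q|(0)\ge Q/2$. By the Cauchy estimates, $|q|\ge Q/4$ on a disc $\{|z|\le r_0\}$ of universal radius. On this disc consider
\[
\chi=-\ln\lambda=2u-\ln|q| .
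\]
By \eqref{e:wan}, $0<\chi\le\ln8$. By \eqref{e:bochner} and the identity $\Delta\ln|q|=-2$,
\[
\Delta\chi=4|q|\sinh\chi\ge Q\chi .
\]
Since $g_0\ge4|dz|^2$, the Euclidean Laplacian of $\chi$ is at least $4Q\chi$. Comparison with the Bessel function $I_0(2\sqrt Q\,|z|)$ gives $\chi(0)\le Ce^{-r_0\sqrt Q}$. Finally $K\ge1/(1-\lambda(0))\ge1/\chi(0)$, so $\ln K\ge r_0\sqrt Q-C$.
\end{proof}

\begin{prop}\label{p:Lcr}
We have $\Lip(h)\asymp1+\crn\phi$.
\end{prop}

\begin{proof}
The upper bound is \eqref{e:lip} together with Lemma \ref{l:N}(1). For the lower bound, put $L=\Lip(h)\ge1$. Consider a quadruple of cross-ratio $-1$. After an isometry of the domain it consists of the points $\pm e^{\pm i\pi/4}$, which cut the circle into four equal arcs.

Let $I$ be the arc containing $1$, and let $H$ be the closed half-plane with ideal boundary $\phi(I)$. The function $s=d(h,H)$ is subharmonic. Since $h$ is continuous on the closed disc, $s$ vanishes near each interior point of $I$. The disc
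\[
D_0=\{|z-1/2|\le3/5\}
\]
contains $0$ in its interior, and meets the unit circle only in the interior of $I$. Extended by zero outside the unit disc, $s$ is thus subharmonic near $D_0$.

Let $\omega$ be the harmonic measure of $D_0$ at $0$. Let $\gamma$ be the part of $\partial D_0$ inside the unit disc, so that $\omega(\gamma)<1$. Using $s(z)\le s(0)+L\,d(0,z)$, we obtain
\[
s(0)\le\int_\gamma s\,d\omega\le\omega(\gamma)\,s(0)+L\int_\gamma d(0,z)\,d\omega(z).
\]
The last integral is a finite universal constant, because $d(0,z)$ has only logarithmic singularities at the ends of $\gamma$. Hence $s(0)\le CL$.

By rotation, $h(0)$ is within distance $CL$ of each of the four half-planes defined by the image quadruple. So opposite sides of the image quadrilateral are at distance at most $2CL$. By \eqref{e:cr} and the inequality $\sinh^2(t/2)\le e^t$, we conclude that $\crn\phi\le2CL$.
\end{proof}

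Together with \eqref{e:LQ}, these two propositions give
\begin{equation}\label{e:large}
1+\crn\phi\ \asymp\ 1+\ln K\ \asymp\ 1+\sqrt Q .
\end{equation}

\subsection{Small distortion}

We recall the classical distortion theorem \cite[Chapter 10]{AVV}: if $\phi$ has a $K_0$-quasiconformal extension, then
\begin{equation}\label{e:classical}
\crn\phi\le\pi(K_0-K_0^{-1}).
\end{equation}
The following lemma is implicit in the work of Tam and Wan \cite{TW}. We include a proof.

\begin{lemma}\label{l:small}
There is $\delta>0$ such that $Q\le C\crn\phi$ whenever $\crn\phi\le\delta$.
\end{lemma}

\begin{proof}
We first show that $Q\to0$ as $\crn\phi\to0$. Otherwise, after composing with isometries, we find maps $h_j$ with $h_j(0)=0$, $\crn{\phi_j}\to0$ and $|q_j|(0)\ge c>0$. By \eqref{e:large} they are uniformly quasiconformal and uniformly Lipschitz. A subsequence converges, uniformly on the closed disc and smoothly inside, to a quasiconformal harmonic map with M\"obius boundary values. By uniqueness the limit is an isometry. Its Hopf differential vanishes, which is a contradiction.

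Now let $\beta(\mu)$ denote the Schwarzian derivative associated with a Beltrami coefficient $\mu$ by the Bers embedding \cite{Leh}. It depends only on the boundary values of the corresponding quasiconformal map of the disc. The map $\beta$ is holomorphic on the unit ball of $L^\infty$ and satisfies $\|\beta(\mu)\|\le6\|\mu\|_\infty$. Hence it is Lipschitz on the ball of radius $1/2$.

Suppose $Q\le1/2$ and put $\mu_0=\bar q/g_0$. By the Ahlfors--Weill theorem \cite{Leh}, $\|\beta(\mu_0)\|=2Q$. By \eqref{e:wan}, $\|\mu_h-\mu_0\|_\infty\le Q^2$. The Beurling--Ahlfors extension of $\phi$ has $\ln K\le2\crn\phi$, so $\|\beta(\mu_h)\|\le6\crn\phi$. Therefore
\[
2Q\le6\crn\phi+CQ^2 .
\]
For small $\delta$ the last term is at most $Q$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem 1.A]
The estimate of $\Lip(h)$ is Proposition \ref{p:Lcr}. For the others, we have three implications:
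\begin{itemize}
\item if $\crn\phi\le\delta$, then $Q\le C\crn\phi$, by Lemma \ref{l:small};
\item if $Q\le1/2$, then $\ln K\le CQ$, since $\lambda\le Q$ by \eqref{e:wan};
\item if $\ln K\le1$, then $\crn\phi\le C\ln K$, by \eqref{e:classical}.
\end{itemize}
So there is $\delta'>0$ such that, if one of $\crn\phi$, $Q$, $\ln K$ is at most $\delta'$, then all three are comparable and bounded. Otherwise all three exceed $\delta'$, and \eqref{e:large} gives $\ln K\asymp\crn\phi$ and $Q\asymp\crn\phi^2$. The theorem holds in both cases.
\end{proof}

\begin{proof}[Proof of Corollary 1.B]
The upper bound follows from Theorem 1.A and \eqref{e:classical}. For the lower bound take $\phi(x)=\sgn(x)|x|^{K_0}$, which has the $K_0$-quasiconformal extension $z\mapsto|z|^{K_0-1}z$ to the upper half-plane. The quadruple $(0,1,2,\infty)$ shows that
\[
\crn\phi\ge\ln(2^{K_0}-1)\ge(K_0-1)\ln2 .
\]
The lower bound of Theorem 1.A concludes the proof.
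\end{proof}

\begin{remark}
Theorem 1.A also gives a two-sided estimate in the setting of \cite{Sep}. Let $S$ be an entire maximal surface in $\AdS^3$ with $\|\lambda\|_\infty<1$, uniformized by the disc. Its left and right projections to $\Hyp^2$ are harmonic diffeomorphisms whose Beltrami coefficients have modulus $\lambda$ \cite{BS}. Let $\phi_l$ and $\phi_r$ be their boundary values. The minimal Lagrangian map $\Phi$ associated with $S$ then satisfies
\[
\ln K(\Phi)=2\ln\frac{1+\|\lambda\|_\infty}{1-\|\lambda\|_\infty}\asymp\crn{\phi_l}\asymp\crn{\phi_r}.
\]
\end{remark}

\end{document}
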